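\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\p}{{\partial}}
\newcommand{\n}{{\nabla}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Kk}{{\mathcal K}}
\newcommand{\Ll}{{\mathcal L}}
\newcommand{\eps}{{\varepsilon}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Blow-up for linearly degenerate systems]{The real Fourier--Mukai transform and blow-up for linearly degenerate systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

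\begin{abstract}
Majda conjectured in 1984 that a smooth solution of a totally linearly degenerate
system of conservation laws can be continued as long as
its values stay in a compact subset of the state space.

We disprove this in every space dimension $n \geq 3$,
by an explicit solution of a system with polynomial fluxes and a strictly convex entropy.
The energy is a quadratic form in $e^F$,
where $F$ is the curvature of the real Fourier--Mukai transform of a graph.

The same kind of blow-up occurs for two standard linearly degenerate systems.
We construct a timelike minimal graph over $\R^{1+4}$ which becomes singular
while its slope stays bounded and its velocity stays arbitrarily small.
Its real Fourier--Mukai transform is a bounded Born--Infeld field
in ten-dimensional spacetime whose derivative blows up.
\end{abstract}

\keywords{linear degeneracy, Majda's conjecture, Born--Infeld equation, timelike minimal submanifold}
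\subjclass[2020]{Primary: 35L65, Secondary: 35B44, 53C42, 53C07}
\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A basic question about a hyperbolic system of conservation laws
\begin{equation} \label{eq:CL}
\p_t U + \sum_{j=1}^n \p_j f_j(U) = 0,
\end{equation}
where $U$ takes values in an open set $\Oo \subset \R^N$, is how its smooth solutions break down.
For symmetrizable systems there are only two ways:
either $U$ leaves every compact subset of $\Oo$, or the first derivatives of $U$ become unbounded
\cite[Chapter 2]{Majda}.
The familiar reason for the second alternative is shock formation,
in which the speed of a wave depends on its own amplitude.
Systems without this dependence are called \emph{totally linearly degenerate}
(Definition \ref{def:LD}).
Majda \cite[p.~89]{Majda} proposed that for them the second alternative never occurs alone.
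We use the following form of his conjecture.

\begin{conjecture}[Majda] \label{conj}
Let \eqref{eq:CL} be symmetrizable and totally linearly degenerate.
If a solution on $[0,T)$ with initial data in $H^s$, $s>n/2+1$,
takes values in a compact subset of $\Oo$,
then it extends as a classical solution beyond $T$.
\end{conjecture}

The standard examples of totally linearly degenerate systems are the Chaplygin gas,
timelike minimal graphs and the Born--Infeld equation \cite{Boillat, Brenier}.
The evidence for the conjecture includes global existence
for data of small total variation when $n=1$ \cite{Bressan},
and for small data in higher dimensions \cite{AAI, Lindblad, Speck}.
Large solutions can break down \cite{NS},
but in all the examples known to us they leave every compact set of states.

Suppose that $0 \in \Oo$. We call a smooth solution $U$ on $[0,T)$, $T<\infty$,
a \emph{bounded blow-up solution} if
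$U(t,\cdot)$ is supported in a fixed compact set,
$U$ takes values in a compact subset of $\Oo$, and
\[
\sup_x |\n U(t,x)| \geq \frac{c}{T-t} \qquad \mbox{for some } c>0.
\]
Our first result disproves Conjecture \ref{conj}.

\begin{theorem}[Theorem \ref{thm:main}] \label{thm:main-1}
For every $n \geq 3$, there is a totally linearly degenerate system \eqref{eq:CL}
with $N=28$, polynomial fluxes and a strictly convex entropy
which has a bounded blow-up solution.
\end{theorem}

The construction has a parallel in the work of Kawai and Yamamoto \cite{KY}.
Following Leung, Yau and Zaslow \cite{LYZ}, they turn the gradient of a graph into
the curvature $F$ of a connection.
They then write the squared volume density of the graph
as a sum of squares of expressions which are linear in $e^F$ \cite[Lemmas 4.3 and 5.5]{KY}.
Any elliptic energy which is a quadratic form in $e^F$ gives a totally linearly degenerate wave system.
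We choose the quadratic form so that the wave system has a solution
\[
u(t,x) = \frac{4H(x)}{t^2+|x|^2}, \qquad t<0, \quad x \in \R^3,
\]
where $H: \R^3 \to \R^7$ is a harmonic cubic polynomial.

The volume functional itself has the same defect, on both sides of the transform.

\begin{theorem}[Theorem \ref{thm:graph}] \label{thm:graph-1}
There is $R>0$ with the following property.
For every small $\delta>0$, the system for timelike minimal graphs of maps $u:\R^{1+4} \to \R^5$
has a bounded blow-up solution with $|\n u|<R$ and $|\p_t u|<\delta$.
\end{theorem}

\begin{theorem}[Theorem \ref{thm:BI}] \label{thm:BI-1}
For every $d \geq 9$, the Born--Infeld system on the space $\R^4 \times T^{d-4}$
has bounded blow-up solutions with arbitrarily small electric field.
\end{theorem}

The closest earlier result is due to Bahouri, Marachli and Perelman \cite{BMP}.
They constructed timelike minimal hypersurfaces which become singular by concentrating at a Simons cone.
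That cone is not a graph over a hyperplane,
so their hypersurfaces do not give bounded solutions of the system for graphs.

Here is the plan of the paper.
Section \ref{sec:FM} recalls the real Fourier--Mukai transform.
Section \ref{sec:basic} collects facts on hyperbolic systems and on singular ordinary differential equations.
Theorems \ref{thm:main-1}, \ref{thm:graph-1} and \ref{thm:BI-1} are proved
in Sections \ref{sec:three}, \ref{sec:four} and \ref{sec:BI}, respectively.
Section \ref{sec:scope} says what remains open, and Appendix \ref{app} lists the notation.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The real Fourier--Mukai transform} \label{sec:FM}

Repeated indices are summed throughout.
Let $u=(u^1,\cdots,u^m)$ be a smooth $\R^m$-valued function
on an open subset $B$ of $\R^n$ or of Minkowski space $\R^{1+n}$.
It defines a section of $B \times T^m \to B$.
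The \emph{real Fourier--Mukai transform} of its graph is the connection
$d+\sqrt{-1}\, u^a dy^a$ on the trivial line bundle over $B \times (T^m)^*$,
where $y^a$ are the coordinates of the dual torus \cite[Section 2]{KY}.
We identify $(T^m)^*$ with $T^m$. The curvature is $\sqrt{-1}\,F$, where
\[
F = du^a \wedge dy^a .
\]
Accordingly, for $X \in \R^n \otimes \R^m$ we set $F_X = X_j^a\, dx^j \wedge dy^a$.
Up to sign, the coefficients of
$e^{F_X} = 1+F_X+F_X^2/2+\cdots$
are the minors of $X$ of all orders.
Thus the linear functions of $e^{F_X}$ are the classical null Lagrangians.

\begin{lemma} \label{lem:quadratic}
Let $W(X)$ be a quadratic form in $e^{F_X}$.
For fixed $X$ and $\xi \in \R^n$, the function $a \mapsto W(X+\xi \otimes a)$ on $\R^m$
is a polynomial of degree at most two.
\end{lemma}

\begin{proof}
Since $(\xi \wedge a)^2=0$, the form
$e^{F_X+\xi \wedge a} = e^{F_X} \wedge (1+\xi \wedge a)$ is affine in $a$.
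\end{proof}

Next let $B \subset \R^{1+n}$. Write $t=x^0$, and let $\eta=\diag(-1,1,\cdots,1)$ in any dimension.
The graph of $u$ is \emph{timelike} if
$g_{\mu\nu}=\eta_{\mu\nu}+\p_\mu u \cdot \p_\nu u$ is Lorentzian,
and it is then \emph{minimal} if
\begin{equation} \label{eq:MS}
\p_\mu \left( \sqrt{-\det g}\; g^{\mu\nu} \p_\nu u \right)=0.
\end{equation}
As usual, for smooth $u$ this is equivalent to $g^{\mu\nu}\p_\mu\p_\nu u=0$.

For a 2-form $F$ on $\R^{1+d}$, regarded as a skew-symmetric matrix, with $\det(\eta+F)<0$, set
\[
\Ll=\sqrt{-\det(\eta+F)}, \qquad (\eta+F)^{-1}=S+\Theta, \qquad G=\Ll\, \Theta,
\]
where $S$ is symmetric and $\Theta$ is skew-symmetric.
The \emph{Born--Infeld equation} is
\begin{equation} \label{eq:BI}
dF=0, \qquad \p_\mu G^{\mu\nu}=0.
\end{equation}
The following correspondence is well known in physics; see \cite{Gibbons}.

\begin{lemma} \label{lem:FM}
A timelike graph is minimal if and only if $F=du^a \wedge dy^a$ satisfies \eqref{eq:BI}.
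\end{lemma}

\begin{proof}
Let $X=(\p_\mu u^a)$, so that $g=\eta+X\,{}^t\!X$. Then $\det(\eta+F)=\det g$ and
\begin{equation} \label{eq:block}
(\eta+F)^{-1}=
\begin{pmatrix} \eta & X \\ -{}^t\!X & 1 \end{pmatrix}^{-1}
=
\begin{pmatrix} g^{-1} & -g^{-1}X \\ {}^t\!X g^{-1} & 1-{}^t\!X g^{-1}X \end{pmatrix}.
\end{equation}
Hence $\Theta$ consists of the off-diagonal blocks. Nothing depends on $y$.
So the base components of $\p_\mu G^{\mu\nu}=0$ are trivial, and the fibre components are \eqref{eq:MS}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Basics on hyperbolic systems} \label{sec:basic}

\subsection{Linear degeneracy}
Consider a system
\begin{equation} \label{eq:QL}
\p_t U + A_j(U)\p_j U=0
\end{equation}
on $\Oo$. For \eqref{eq:CL} we have $A_j=Df_j$.
The system is \emph{hyperbolic} if, for each unit vector $\xi$, the matrix $\xi_jA_j(U)$
is diagonalizable with real eigenvalues $\lambda_1(U,\xi) \leq \cdots \leq \lambda_N(U,\xi)$.
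It is \emph{symmetrizable} if there is a smooth positive definite symmetric matrix $A_0(U)$
such that all the $A_0A_j$ are symmetric. This implies hyperbolicity.

An \emph{entropy} of \eqref{eq:CL} is a function of $U$ which satisfies a further conservation law
for all smooth solutions.
We call it \emph{strictly convex} if its Hessian is positive definite on $\Oo$.
This Hessian is then a symmetrizer \cite[Chapter 1]{Majda}.

\begin{definition} \label{def:LD}
A hyperbolic system is \emph{totally linearly degenerate} if, for all $U$, $\xi$ and $k$,
the derivative of $\lambda_k(\cdot,\xi)$ at $U$ vanishes
in the direction of every eigenvector of $\xi_jA_j(U)$ with eigenvalue $\lambda_k(U,\xi)$.
\end{definition}

The evolution equations contained in \eqref{eq:BI} are
\begin{equation} \label{eq:BIsys}
\p_t F_{ij} = \p_i F_{0j}-\p_j F_{0i}, \qquad \p_t G^{0j} = -\p_i G^{ij}
\qquad (1 \leq i,j \leq d).
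\end{equation}
We call this the \emph{Born--Infeld system}. Its unknown is $U=(F_{ij},G^{0j})$,
and $(F_{0j})$ is the electric field.
The \emph{system for timelike minimal graphs} consists of \eqref{eq:MS} and $\p_t(\p_j u)=\p_j(\p_t u)$.
Its unknown is $U=(\n u, \sqrt{-\det g}\,g^{0\nu}\p_\nu u)$.
The next statement goes back to Boillat \cite{Boillat} for $d=3$.
We include a proof in all dimensions.

\begin{proposition} \label{prop:LD}
Let $R>0$, and let $\delta>0$ be sufficiently small.
On the set where $|(F_{ij})|<R$ and $|(F_{0j})|<\delta$,
the Born--Infeld system is a hyperbolic and totally linearly degenerate system of conservation laws,
with eigenvalues of constant multiplicity.
The same holds for the system for timelike minimal graphs on the set where $|\n u|<R$ and $|\p_t u|<\delta$.
\end{proposition}

\begin{proof}
If $F_{0j}=0$, then $S=\diag(-1,(1-(F_{ij})^2)^{-1})$.
So for small $\delta$ we have $S^{00}<0$, and $(S^{ij})$ is positive definite.
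For covectors $k$ and $a$, the formula for the determinant of a rank two perturbation gives
\[
\Ll(F+k \wedge a)^2=\Ll(F)^2 \left( (1+\Theta(a,k))^2+S(k,k)S(a,a)-S(k,a)^2 \right).
\]
Hence the derivative of $\Ll$ in the direction $k \wedge a'$ is $G(a',k)$,
and the derivative of $G(a',k)$ in the direction $k \wedge a$ is
\begin{equation} \label{eq:second}
\Ll \left( S(k,k)S(a,a')-S(k,a)S(k,a') \right).
\end{equation}
For $k=dt$ this is negative definite on spatial covectors.
Therefore $(F_{0j}) \mapsto (G^{0j})$ is a diffeomorphism of the ball onto its image,
and $U$ is a coordinate system on our set.

For a unit spatial covector $\xi$, put $k=-\lambda\, dt+\xi$.
The equation $S(k,k)=0$ has two simple roots $\lambda_-<0<\lambda_+$.
For each root, \eqref{eq:second} shows that the variations $k \wedge a$ of $F$ with $S(k,a)=0$
are eigenvectors with that eigenvalue. They form a space of dimension $d-1$.
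The flux of \eqref{eq:BIsys} in the direction $\xi$ consists of
a spatial 2-form divisible by $\xi$ and a vector orthogonal to $\xi$.
So its Jacobian has rank at most $2(d-1)$.
It follows that the Jacobian is diagonalizable, with eigenvalues $\lambda_-$, $0$ and $\lambda_+$.

The derivative of $S(k,k)={}^tk(\eta+F)^{-1}k$ in the direction $k \wedge a$ equals $-2S(k,k)\Theta(a,k)$.
It vanishes when $S(k,k)=0$. Thus $\lambda_\pm$ have zero derivative along their eigenvectors.

For graphs, restrict this argument to 2-forms of the type $X^a_\mu dx^\mu \wedge dy^a$,
with $k$ in the base and $a$ in the fibre.
By \eqref{eq:block}, the condition $S(k,a)=0$ is automatic.
So each of $\lambda_\pm$ has $m$ independent eigenvectors, while the Jacobian has rank at most $2m$.
\end{proof}

In the variables $v=\p_t u$ and $X_j=\p_j u$, the equation for minimal graphs can also be written as
\begin{equation} \label{eq:sym}
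-g^{00}\p_t v-2g^{0j}\p_j v-g^{ij}\p_i X_j=0, \qquad g^{ij}(\p_t X_j-\p_j v)=0.
\end{equation}
This system is symmetric hyperbolic on the set in Proposition \ref{prop:LD}.

\subsection{Localization}
Our solutions will be self-similar at first. The next lemma gives them compact support.

\begin{lemma} \label{lem:cut}
Let \eqref{eq:QL} be symmetrizable on $\Oo \ni 0$.
Let $U$ be a smooth solution on $([-1,0] \times \R^n) \setminus \{(0,0)\}$.
Let $U_\eps$, $0<\eps \leq 1$, be smooth functions on $\R^n$ such that
\begin{enumerate}
\item $U$ and all the $U_\eps$ take values in one compact subset of $\Oo$;
\item $U_\eps=U(-\eps,\cdot)$ for $|x| \leq 3$, and the $U_\eps$ are supported in a fixed ball;
\item each derivative of $U_\eps$ is bounded on $\{|x| \geq 1\}$ uniformly in $\eps$.
\end{enumerate}
Then, for small $\eps$, there is a smooth solution on $[-\eps,0) \times \R^n$ with initial value $U_\eps$.
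It equals $U$ for $|x| \leq 2$, is supported in a fixed ball, and takes values in a compact subset of $\Oo$.
\end{lemma}

\begin{proof}
We use local existence for symmetrizable systems, and uniqueness in domains of dependence
\cite{Kato}, \cite[Chapter 2]{Majda}.
The existence time depends only on a Sobolev norm of the data and on a compact set containing their values.

On balls of a fixed small radius centered in $\{|x| \geq 3/2\}$, cut off $U_\eps$ to its value at the center.
The resulting data are uniformly smooth and lie in a fixed compact subset of $\Oo$.
Their solutions patch together to a solution on $\{|x| \geq 3/2\}$
with values in a compact subset of $\Oo$, for a time independent of $\eps$.
If $\eps$ is small, this solution exists on $[-\eps,0]$.
By the finite speed of propagation, it vanishes for large $|x|$ and equals $U$ for $3/2 \leq |x| \leq 2$.
Extend it by $U$ to $\{|x| \leq 3/2\}$.
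\end{proof}

\subsection{Singular ordinary differential equations}
We need the classical theorem of Briot and Bouquet with a parameter.

\begin{lemma} \label{lem:BB}
Let $\Phi(x,Y,\beta)$ be real analytic near $(0,Y_0,0) \in \R \times \R^k \times \R$,
and let $Y_\beta$ be an analytic curve with $\Phi(0,Y_\beta,\beta)=0$.
Suppose that no eigenvalue of $A=\p_Y\Phi(0,Y_0,0)$ is a positive integer.
Then, for small $\beta$, the problem
\[
x\, dY/dx=\Phi(x,Y,\beta), \qquad Y(0)=Y_\beta
\]
has a unique analytic solution, and it is jointly analytic in $(x,\beta)$ near $(0,0)$.
\end{lemma}

\begin{proof}
Consider the Banach space of series $Z=\sum_{j \geq 1}Z_jx^j$ with $\sum |Z_j|<\infty$.
The matrices $(j-A)^{-1}$ define a bounded operator $I$ on it, inverse to $x\,d/dx-A$.
The function given by $Y(\eps x)=Y_\beta+Z(x)$ is a solution if
\[
Z=I\left( \Phi(\eps x,Y_\beta+Z,\beta)-AZ \right).
\]
The right hand side is analytic in $(\eps,\beta,Z)$.
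It vanishes at the origin, and so does its derivative in $Z$.
Apply the implicit function theorem and fix a small $\eps>0$.
Uniqueness holds because the Taylor coefficients are determined recursively.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Blow-up for a system with a convex entropy} \label{sec:three}

Let $V_l$ be the space of traceless symmetric $l$-tensors on $\R^3$,
with the norm given by the sum of the squares of all components.
It is the irreducible representation of ${\rm SO}(3)$ of dimension $2l+1$.
We consider maps $u:\R^{1+3} \to V_3$. Their spatial gradients $X_{i,abc}=\p_i u_{abc}$ lie in
\[
\R^3 \otimes V_3 \cong V_2 \oplus V_3 \oplus V_4.
\]
We write $X_i=(X_{i,abc}) \in V_3$.
A function $W$ on $\R^3 \otimes V_3$ defines a system of $28$ conservation laws
\begin{equation} \label{eq:wave}
\p_t v=\p_j \left( \frac{\p W}{\p X_j}(X) \right), \qquad \p_t X_j=\p_j v
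\end{equation}
for $U=(v,X)$, where $v \in V_3$.

To define $W$, put
\begin{align*}
\ell_{ij}&=X_{p,pij}, \\
N'_{ij}&=X_{i,jab}X_{p,pab}-X_{p,jab}X_{i,pab}, \\
N''_{ij}&=X_{p,ipa}X_{k,jka}-X_{k,ipa}X_{p,jka},
\end{align*}
and let $N_0$ be the traceless symmetric part of $(5N''-8N')/100$.
The formula
\[
\varphi(u,u',u'')=\epsilon_{ijk}\,u_{iab}\,u'_{jbc}\,u''_{kca}
\]
defines an alternating 3-form on $V_3$.
For a unit vector $e \in \R^3$, let an index $e$ denote contraction with $e$, and put
\[
\kappa_e=\epsilon_{ijk}\,e_i X_{j,kee}, \qquad
\psi_e=\epsilon_{ijk}\,e_i \left( X_{e,eee}X_{j,kee}-X_{j,eee}X_{e,kee} \right).
\]
Each of $\ell$, $N'$, $N''$, $\varphi(X_1,X_2,X_3)$, $\kappa_e$ and $\psi_e$
is a linear combination of minors of $X$. Hence
\begin{align*}
W_0&=\frac14|X|^2+\frac{5}{12}|\ell-N_0|^2-\frac{3}{16}\tr N'+\frac{1}{12}\varphi(X_1,X_2,X_3), \\
W_1&=\int_{S^2} \left( \kappa_e^2+\psi_e^2 \right) de
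\end{align*}
are quadratic forms in $e^{F_X}$. Both are ${\rm SO}(3)$-invariant.

\begin{theorem} \label{thm:main}
Let $W=W_0+KW_1$ for a sufficiently large constant $K$, and let
$\Oo=\{\,(v,X) \mid D^2W(X)>0\,\}$. Then $0 \in \Oo$.
The system \eqref{eq:wave} on $\Oo$ has a strictly convex entropy,
is totally linearly degenerate, and has a bounded blow-up solution.
The same is true on $\R^n$ for $n>3$, with zero fluxes in the additional directions.
\end{theorem}

\begin{remark}
\v{S}ver\'ak and Yan \cite{SY} used invariant null Lagrangians to obtain convexity along the gradient image
of an equivariant map, in their construction of singular minimizers. We borrow this idea.
Their convex extension away from that image is not available here,
since $W$ has to remain quadratic in $e^{F_X}$. The term $W_1$ takes its place.
The radial equation \eqref{eq:radial} below resembles the equivariant Yang--Mills equation,
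and our profile has the same rational form as the self-similar Yang--Mills fields in \cite{BB}.
\end{remark}

We first compute $W$ on equivariant maps. Define $H:\R^3 \to V_3$ by
\[
H(x)_{abc}=5x_ax_bx_c-|x|^2(\delta_{ab}x_c+\delta_{bc}x_a+\delta_{ca}x_b).
\]
Then $|H|^2=10$ on $S^2$. Let $r=|x|$, $\theta=x/r$ and $u=\rho(t,r)H(\theta)$.
The gradient of $u$ depends only on $\theta$, $q=\rho_r$ and $s=\rho/r$.
We denote it by $X(\theta,q,s)$, and let $\Pi_\theta$ be the plane $\{X(\theta,q,s) \mid q,s \in \R\}$.
For $\theta=(0,0,1)$, the nonzero components are, up to the symmetry in the last three indices,
\begin{equation} \label{eq:comp}
\begin{gathered}
X_{3,333}=2q, \qquad X_{3,3\alpha\beta}=-q\,\delta_{\alpha\beta}, \qquad
X_{\gamma,33\alpha}=4s\,\delta_{\gamma\alpha}, \\
X_{\gamma,\alpha\beta\mu}
=-s\,(\delta_{\alpha\beta}\delta_{\mu\gamma}+\delta_{\beta\mu}\delta_{\alpha\gamma}+\delta_{\mu\alpha}\delta_{\beta\gamma}),
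\end{gathered}
\end{equation}
where $\alpha,\beta,\gamma,\mu \in \{1,2\}$.

\begin{lemma} \label{lem:restrict}
At $X=X(\theta,q,s)$ we have $\kappa_e=\psi_e=0$ for all $e$, and $W_0=5w(q,s)$, where
\[
w(q,s)=q^2+qs+\frac{25}{2}s^2-4s^3+\frac12 s^4.
\]
\end{lemma}

\begin{proof}
The reflection in a plane containing $e$ and $\theta$ fixes $e$ and $X$.
It changes the signs of $\kappa_e$ and $\psi_e$, so they vanish.

Let $\theta=(0,0,1)$ and $P=\diag(-1,-1,2)$.
From \eqref{eq:comp} we get $|X|^2=10q^2+120s^2$ and $\ell=(q+4s)P$.
By symmetry, $N'$ and $N''$ are diagonal, with equal first two entries. We compute
\begin{align*}
N'_{33}&=6q(q+4s)-(6q^2-16qs)=40qs, \\
2N'_{11}&=24s(q+4s)-(56s^2-16qs)=40qs+40s^2, \\
N''_{33}&=4(q+4s)^2-(4q^2-16qs+32s^2)=48qs+32s^2, \\
2N''_{11}&=2(q+4s)^2-(2q^2-16qs+24s^2)=32qs+8s^2.
\end{align*}
Hence $N_0=s^2P$ and $\tr N'=80qs+40s^2$.

Let $E_{ij}$ be the symmetric matrix with ones in the places $(i,j)$ and $(j,i)$.
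The three matrices $(X_{p,iab})_{a,b}$, $i=1,2,3$, are
\[
\begin{array}{llll}
p=1: & s\diag(-3,-1,4), & -sE_{12}, & 4sE_{13}, \\
p=2: & -sE_{12}, & s\diag(-1,-3,4), & 4sE_{23}, \\
p=3: & -qE_{13}, & -qE_{23}, & qP.
\end{array}
\]
The terms $ijk=123,231,312,213,321,132$ of $\varphi$ give
\[
\varphi(X_1,X_2,X_3)=(26+4+4+2+12+12)\,qs^2=60qs^2.
\]
Since $|P|^2=6$, we obtain
\[
\frac{W_0}{5}=\frac12(q^2+12s^2)+\frac12(q+4s-s^2)^2-3qs-\frac32s^2+qs^2=w(q,s). \qedhere
\]
\end{proof}

\begin{lemma} \label{lem:explicit}
Let $u=4H(x)/(t^2+|x|^2)$.
For every $K$, the pair $(\p_tu,\n u)$ is a bounded smooth solution of \eqref{eq:wave}
on $\R^{1+3} \setminus \{(0,0)\}$. Moreover, $\n u$ takes values in the compact set
\[
\Kk=\left\{\, X(\theta,q,s) \;\middle|\; \theta \in S^2,\ 0 \leq s \leq 4,\ s \leq q \leq 3s-s^2/2 \,\right\}.
\]
\end{lemma}

\begin{proof}
For $u=\rho H(\theta)$, the map $\p_t^2u-\p_j(\p W/\p X_j)$ is ${\rm SO}(3)$-equivariant.
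Its value at $x \neq 0$ is fixed by the rotations about $\theta$, so it is a multiple of $H(\theta)$.
Therefore it vanishes if the action $\int (|\p_tu|^2/2-W)$ is stationary under variations of $\rho$.
By Lemma \ref{lem:restrict}, the reduced Lagrangian is a constant multiple of
$r^2(\rho_t^2-w(\rho_r,\rho/r))$. Its Euler--Lagrange equation is
\begin{equation} \label{eq:radial}
\rho_{tt}=\rho_{rr}+\frac{2\rho_r}{r}-\frac{12\rho}{r^2}+\frac{6\rho^2}{r^3}-\frac{\rho^3}{r^4}.
\end{equation}
For $\rho=r^3\phi$ this reads
$\phi_{tt}-\phi_{rr}-8\phi_r/r=6\phi^2-r^2\phi^3$.
If $\phi=4/(t^2+r^2)$, both sides equal $96(t^2+r^2)^{-2}-64r^2(t^2+r^2)^{-3}$.

For this solution, $s=4r^2/(t^2+r^2) \in [0,4]$ and $q=3s-s^2/2$.
Finally, $\p_tu$ is bounded because it is homogeneous of degree zero.
\end{proof}

The main step is the convexity of $W$ on $\Kk$. Note that
\begin{equation} \label{eq:range}
0<s \leq q<3s \qquad \mbox{on } \Kk \setminus \{0\}.
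\end{equation}
The subspace $V_4 \oplus V_2$ of $\R^3 \otimes V_3$ consists of the tensors
\begin{equation} \label{eq:AB}
\begin{aligned}
X_{p,abc}=A_{pabc}&+5(\delta_{pa}B_{bc}+\delta_{pb}B_{ca}+\delta_{pc}B_{ab}) \\
&-2(\delta_{ab}B_{cp}+\delta_{bc}B_{ap}+\delta_{ca}B_{bp})
\end{aligned}
\end{equation}
with $A \in V_4$ and $B \in V_2$.
Comparing with \eqref{eq:comp}, we see that $X(\theta,4,-1) \in V_4$ and $X(\theta,3,1) \in V_2$. Moreover,
\begin{equation} \label{eq:split}
X(\theta,q,s)=\frac{q-3s}{7}\,X(\theta,4,-1)+\frac{q+4s}{7}\,X(\theta,3,1).
\end{equation}

\begin{lemma} \label{lem:kernel}
Let $X=X(\theta,q,s) \in \Kk$. Then $D^2W_1(X)$ is positive semidefinite.
Its kernel is $V_4 \oplus V_2$ if $X=0$, and is $\Pi_\theta \oplus \mathfrak{so}(3)X$ if $X \neq 0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:restrict},
\[
D^2W_1(X)(E,E)=2\int_{S^2} \left( \kappa_e(E)^2+(D\psi_e(X)E)^2 \right) de.
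\]
The common kernel of the $\kappa_e$ is a proper invariant subspace which contains every $\Pi_\theta$.
Hence it is $V_4 \oplus V_2$. This settles the case $X=0$.

For the tensor \eqref{eq:AB} we have, modulo multiples of $e$,
\[
X_{j,eee} \equiv A_{jeee}-6B_{je}, \qquad X_{e,kee} \equiv A_{keee}+8B_{ke}.
\]
Thus $\psi_e=-14\,\epsilon_{ijk}\,e_iA_{jeee}B_{ke}$ on $V_4 \oplus V_2$.
Regard $A$ and $B$ as the spherical harmonics $e \mapsto A_{eeee}$ and $e \mapsto B_{ee}$.
Then the function $e \mapsto \psi_e$ is a nonzero constant multiple of their Poisson bracket $\{A,B\}$ on $S^2$.

Now let $X \neq 0$. Use the height $h=e \cdot \theta$ and the longitude $\vartheta$ as coordinates on $S^2$.
By \eqref{eq:range} and \eqref{eq:split}, the harmonics $A$ and $B$ of $X$ are nonzero multiples of
$35h^4-30h^2+3$ and $3h^2-1$.
An element $(A',B')$ of $V_4 \oplus V_2$ lies in the kernel if and only if $\{A',B\}+\{A,B'\}=0$.
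This says that
\[
\p_\vartheta A'=c\,(7h^2-3)\,\p_\vartheta B'
\]
for a certain constant $c \neq 0$. Expand in Fourier modes in $\vartheta$.
The modes of orders $3$ and $4$ of $A'$ vanish, since $B'$ has no such modes.
The modes of order $2$ of $A'$ and $B'$ are multiples of $(7h^2-1)(1-h^2)$ and $1-h^2$, respectively,
so both vanish.
In order $1$, $A'$ is determined by $B'$.
The modes of order $0$ form $\Pi_\theta$.
So the kernel has dimension at most four.
It contains the four-dimensional space $\Pi_\theta \oplus \mathfrak{so}(3)X$,
because $W_1$ vanishes on all the planes $\Pi_{\theta'}$.
\end{proof}

\begin{lemma} \label{lem:convex}
If $K$ is large, then $D^2W$ is positive definite at every point of $\Kk$.
\end{lemma}

\begin{proof}
We first show that $D^2W_0(X)$ is positive definite on the kernel in Lemma \ref{lem:kernel}.
It is positive definite on $\Pi_\theta$, because
\[
D^2w=\begin{pmatrix} 2 & 1 \\ 1 & 1+6(s-2)^2 \end{pmatrix}.
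\]
At $X=0$ the Hessian is ${\rm SO}(3)$-invariant.
By Schur's lemma it makes $V_4$ and $V_2$ orthogonal, and it is a multiple of the metric on each.
Both multiples are positive, since $\Pi_\theta$ meets both summands.

Let $X \neq 0$. The rotations about $\theta$ preserve $D^2W_0(X)$.
They fix $\Pi_\theta$ pointwise and rotate the plane $\mathfrak{so}(3)X$.
So the two planes are orthogonal for $D^2W_0(X)$, and on the second it is a multiple of the metric.
Let $J_1,J_2,J_3$ be the standard generators of $\mathfrak{so}(3)$.
Differentiate the constant function $\tau \mapsto W_0(e^{\tau J_i}X)$ twice, and recall that
$-\sum J_i^2$ acts on $V_l$ as $l(l+1)$. By \eqref{eq:split},
\begin{align*}
\sum_i D^2W_0(X)(J_iX,J_iX)&=DW_0(X)\Big(-\sum_i J_i^2X\Big) \\
&=10\left( (7q-12s)w_q+(6s-q)w_s \right).
\end{align*}
Here $w_q=2q+s$ and $w_s=q+s\,(7+2(s-3)^2)$. Using \eqref{eq:range}, we obtain
\begin{align*}
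(7q-12s)w_q+(6s-q)w_s&=13q^2-11qs-12s^2+s(6s-q)(7+2(s-3)^2) \\
&\geq 13q^2-11qs+9s^2>0.
\end{align*}
This proves the claim.

If the lemma were false, there would be $K_j \to \infty$, points $X^{(j)} \in \Kk$ and unit vectors $E_j$ with
$D^2(W_0+K_jW_1)(X^{(j)})(E_j,E_j) \leq 0$.
A limit point $(X,E)$ would satisfy $D^2W_1(X)(E,E)=0$ and $D^2W_0(X)(E,E) \leq 0$.
This contradicts the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $K$ as in Lemma \ref{lem:convex}, so that $V_3 \times \Kk \subset \Oo$.
Every smooth solution of \eqref{eq:wave} satisfies
\[
\p_t \left( \frac12|v|^2+W(X) \right)=\p_j \left( v \cdot \frac{\p W}{\p X_j} \right).
\]
Thus $|v|^2/2+W(X)$ is a strictly convex entropy on $\Oo$.

Fix a unit vector $\xi \in \R^3$. Let $\mu_1,\cdots,\mu_7>0$ be the eigenvalues of the quadratic form
\begin{equation} \label{eq:acoustic}
a \mapsto D^2W(X)(\xi \otimes a,\xi \otimes a)
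\end{equation}
on $V_3$.
The eigenvalues of the system are the numbers $\pm\sqrt{\mu_i}$, together with $0$ of constant multiplicity $14$.
An eigenvector with nonzero eigenvalue has $X$-component of the form $\xi \otimes a$.
By Lemma \ref{lem:quadratic}, the form \eqref{eq:acoustic} does not change when $X$ moves in such a direction.
So the system is totally linearly degenerate.

Let $u$ be as in Lemma \ref{lem:explicit}, and let $U=(\p_tu,\n u)$.
Given $\delta>0$, take a smooth compactly supported function $\chi(r)$ with
$0 \leq \chi \leq 1$, $\chi=1$ for $r \leq 3$, and $|r\chi'| \leq \delta$.
Put $\widetilde U=(\chi\,\p_tu,\n(\chi u))$. Then
\[
\n(\chi u)=X(\theta,\chi q+r\chi's,\chi s).
\]
Since $\Kk$ is star-shaped about $0$, this is within $O(\delta)$ of $\Kk$.
So for small $\delta$, the functions $b\,\widetilde U$ with $0 \leq b \leq 1$
take values in one compact subset of $\Oo$.
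Apply Lemma \ref{lem:cut} with $U_\eps=\widetilde U(-\eps,\cdot)$.
By homogeneity, $\sup_{|x| \leq |t|}|\n U(t,x)|=c/|t|$ with $c>0$.
After a translation in time we have a bounded blow-up solution.

For $n>3$, write $x=(x',x'') \in \R^3 \times \R^{n-3}$.
The extended system has the same entropy and is again totally linearly degenerate.
Apply Lemma \ref{lem:cut} to the solution $U(t-|x''|^2,x')$ and the data
$\chi(|x''|)\,\widetilde U(-\eps-|x''|^2,x')$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Blow-up for timelike minimal graphs} \label{sec:four}

\begin{theorem} \label{thm:graph}
There is $R>0$ such that, for every small $\delta>0$,
the system for timelike minimal graphs with $n=4$ and $m=5$,
on the set where $|\n u|<R$ and $|\p_tu|<\delta$,
has a bounded blow-up solution.
\end{theorem}

\begin{remark}
Our solutions are close to a static minimal cone of the type found by Lawson and Osserman \cite{LO}.
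This particular cone, and the entire minimal graph which spirals around it,
belong to a family studied by Xu, Yang and Zhang \cite{XYZ}.
We reprove the little that we need about them.
Producing self-similar solutions from such a spiral is an idea familiar from wave maps;
see Bizo\'n \cite{Bizon}.
\end{remark}

Identify $\R^4$ with ${\mathbb C}^2$ and $\R^5$ with $V_2$.
Let $\pi:{\mathbb C}^2 \to \R^3$ be the quadratic Hopf map, with $|\pi(x)|=|x|^2$.
Define a ${\rm U}(2)$-equivariant quartic polynomial by
\[
\Lambda(x)=\sqrt{3/2}\,\left( \pi(x) \otimes \pi(x)-\tfrac13|x|^4\,{\rm id} \right).
\]
On $S^3$ we have $|\Lambda|=1$. The differential of $\Lambda|_{S^3}$ kills the Hopf fibres
and multiplies horizontal lengths by $\sqrt{12}$.

Let $u=\rho(t,r)\Lambda(x/r)$. The volume of the graph is a constant multiple of
\[
\int r(r^2+12\rho^2)\sqrt{Q}\;dr\,dt, \qquad Q=1+\rho_r^2-\rho_t^2.
\]
The vectors in $V_2$ fixed by the stabilizer of $x \neq 0$ are the multiples of $\Lambda(x)$.
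So, as in Lemma \ref{lem:explicit}, the equation \eqref{eq:MS} reduces to the Euler--Lagrange equation
\begin{equation} \label{eq:rho}
(1-\rho_t^2)\rho_{rr}+2\rho_r\rho_t\rho_{rt}-(1+\rho_r^2)\rho_{tt}
=Q\left( \frac{24\rho-2r\rho_r}{r^2+12\rho^2}-\frac{\rho_r}{r} \right).
\end{equation}
For $t<0$ we look for solutions $\rho=r\,s(z)$ with $z=-r/t$.
Let a dot denote $z\,d/dz$, and put $p=\dot s$. Then
\begin{equation} \label{eq:deriv}
\rho_r=s+p, \qquad \rho_t=zp, \qquad |\n u|^2=(s+p)^2+24s^2,
\end{equation}
and \eqref{eq:rho} becomes
\begin{equation} \label{eq:ODE}
\dot s=p, \qquad D\,(\dot p+p)=Q\,\Psi(s,p),
\end{equation}
where
\begin{gather*}
D=1-z^2(1+s^2), \qquad Q=1+(s+p)^2-z^2p^2, \\
\Psi(s,p)=\frac{s(21-12s^2)-(3+12s^2)p}{1+12s^2}.
\end{gather*}
The constant $(s,p)=(s_*,0)$ with $s_*=\sqrt7/2$ is a solution. It is the static cone.
On it we have
\begin{equation} \label{eq:lin}
Q\,\p_s\Psi=-\frac{21}{4}, \qquad Q\,\p_p\Psi=-3,
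\end{equation}
and $D$ vanishes at $z_*=2/\sqrt{11}$.
We need a solution which is regular at $z=0$, at $D=0$ and at $z=\infty$.

We begin at $z=0$. For $\gamma>0$ put $z=\gamma\tau$, so that the dot is also $\tau\,d/d\tau$.
In the variable $\tau$, the system \eqref{eq:ODE} makes sense for $\gamma=0$ as well.

\begin{lemma} \label{lem:inner}
For small $\gamma \geq 0$ there is a solution of \eqref{eq:ODE} near $\tau=0$ of the form
$s=\tau^3a(\tau^2,\gamma)$, where $a$ is analytic and $a(0,\gamma)=1$.
For $\gamma=0$ it exists for all $\tau>0$, and $(s,p) \to (s_*,0)$ as $\tau \to \infty$.
\end{lemma}

\begin{proof}
Put $s=\tau^3a$, $p=\tau^3b$ and $x=\tau^2$. Then \eqref{eq:ODE} becomes
\[
2x\frac{da}{dx}=b-3a, \qquad
2x\frac{db}{dx}=-4b+\frac{Q}{D} \cdot \frac{a(21-12x^3a^2)-(3+12x^3a^2)b}{1+12x^3a^2},
\]
with $D=1-\gamma^2x(1+x^3a^2)$ and $Q=1+x^3(a+b)^2-\gamma^2x^4b^2$.
At $x=0$ the right hand sides are $b-3a$ and $21a-7b$, which vanish at $(1,3)$.
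Lemma \ref{lem:BB} applies, the eigenvalues being $0$ and $-5$.

Let $\gamma=0$ and $q=s+p$. The system is
\[
\dot s=q-s, \qquad \dot q=(1+q^2)\,\frac{24s-(3+12s^2)q}{1+12s^2}.
\]
The square $[0,2]^2$ is forward invariant; on the side $q=2$ the numerator is $-6(2s-1)^2$.
Our solution lies in this square for small $\tau$, and hence for all $\tau$. The function
\[
M=\frac{(1+12s^2)(1+sq)}{(1+s^2)^2\sqrt{1+q^2}}
\qquad \mbox{satisfies} \qquad
\frac{\dot M}{M}=\frac{4(q-s)^2}{(1+sq)(1+s^2)}.
\]
So the limit set of the solution is an invariant subset of $\{q=s\}$ on which $M>M(0,0)$.
Such a set consists of equilibria. The only equilibria in the square are $(0,0)$ and $(s_*,s_*)$.
\end{proof}

\begin{lemma} \label{lem:outer}
Fix $z_0 \in (0,z_*)$. There is a family of analytic solutions $(s_\beta,p_\beta)$ of \eqref{eq:ODE}
on $[z_0,\infty)$, for small $|\beta|$, with the following properties.
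\begin{enumerate}
\item $s_\beta$ is a smooth function of $\beta$ and $\zeta=1/z \in [0,1/z_0]$, and $s_0 \equiv s_*$.
\item The derivative of $(s_\beta(z_0),p_\beta(z_0))$ at $\beta=0$ is not zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Near $(z,s,p)=(z_*,s_*,0)$, take $D$ as the independent variable.
We have $z^2=(1-D)/(1+s^2)$ and $\dot D=-2z^2(1+s^2+sp)$, which equals $-2$ at this point.
The system \eqref{eq:ODE} is equivalent to
\[
D\frac{ds}{dD}=\frac{Dp}{\dot D}, \qquad D\frac{dp}{dD}=\frac{Q\Psi-Dp}{\dot D}.
\]
At $D=0$ the right hand sides vanish on the curve $\Psi=0$, which we parametrize by $s=s_*+\beta$.
By \eqref{eq:lin}, their Jacobian in $(s,p)$ has eigenvalues $0$ and $3/2$.
Lemma \ref{lem:BB} gives analytic solutions on a fixed interval around $z_*$,
with $s_\beta=s_*+\beta$ at the point where $D=0$.
By uniqueness, $s_0 \equiv s_*$.

In the variable $\zeta$, the system reads
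\[
(\zeta^2-1-s^2)\,s''=\left( 1+(s-\zeta s')^2-(s')^2 \right)\Psi(s,-\zeta s').
\]
Along $s \equiv s_*$ this equation is regular for all $\zeta \geq 0$ except $1/z_*$.
Smooth dependence on initial values gives (1).

The derivative of $(s_\beta,p_\beta)$ at $\beta=0$ solves the linearized system,
and its first component equals $1$ at $z_*$.
So it is not zero slightly to the left of $z_*$.
The linearized system is regular on $(0,z_*)$, and (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
By \eqref{eq:lin}, the linearization of \eqref{eq:ODE} at $(s_*,0)$ for $z=0$
has characteristic polynomial $\lambda^2+4\lambda+21/4$.
So there is a real linear coordinate $Z \in {\mathbb C}$ on the $(s-s_*,p)$-plane in which
\[
\dot Z=\left( -2+\frac{\sqrt{-5}}{2}+O(|Z|+z^2) \right) Z.
\]
Since $\sqrt5/2>1$, we can fix $\eps_0>0$ and $z_0 \in (0,z_*)$ such that $D>0$ and
\begin{equation} \label{eq:spiral}
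z\frac{d}{dz}\log|Z| \leq -1, \qquad z\frac{d}{dz}\arg Z \geq 1
\end{equation}
whenever $0<|Z| \leq \eps_0$ and $z \leq z_0$.

Consider the solutions of Lemma \ref{lem:inner}.
For $\gamma=0$ there is $\tau_1$ with $0<|Z|<\eps_0$ at $\tau=\tau_1$.
For small $\gamma>0$, the solution exists up to $\tau_1$, depends continuously on $\gamma$,
and satisfies the same inequalities there.
By \eqref{eq:spiral} it continues up to $z=z_0$, with
\begin{equation} \label{eq:decay}
0<|Z| \leq \eps_0\,\gamma\tau_1/z \qquad (\gamma\tau_1 \leq z \leq z_0).
\end{equation}
On this interval $\arg Z$ increases by at least $\log(z_0/\gamma\tau_1)$.
Let $Z_{\rm in}(\gamma)$ be the value at $z_0$.
As $\gamma \to 0$, we have $Z_{\rm in}(\gamma) \to 0$,
and a continuous branch of $\arg Z_{\rm in}(\gamma)$ tends to $+\infty$.

By Lemma \ref{lem:outer} (2), the values at $z_0$ of the solutions $(s_\beta,p_\beta)$ with small $\beta>0$
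form an arc $\arg Z=\vartheta(|Z|)$ issuing from $0$, where $\vartheta$ is continuous and bounded.
The continuous function $\arg Z_{\rm in}(\gamma)-\vartheta(|Z_{\rm in}(\gamma)|)$ tends to $+\infty$.
Hence it lies in $2\pi{\mathbb Z}$ along a sequence $\gamma_j \to 0$.
For each $\gamma_j$, the inner solution agrees at $z_0$ with some $(s_{\beta_j},p_{\beta_j})$,
and $\beta_j \to 0$.
Together they form an analytic solution of \eqref{eq:ODE} on $(0,\infty)$.

Let $u_j=r\,s(z)\Lambda(x/r)$ be the corresponding map. It is homogeneous of degree one in $(t,x)$.
Near $x=0$,
\[
u_j=\frac{\Lambda(x)}{(\gamma_j|t|)^3}\; a\left( \frac{|x|^2}{\gamma_j^2t^2},\gamma_j \right).
\]
By this formula and Lemma \ref{lem:outer} (1), $u_j$ is smooth on $\{t \leq 0\} \setminus \{(0,0)\}$.
It is not affine in $x$ near $x=0$, so
$\sup_{|x| \leq |t|}|\n^2u_j|=c_j/|t|$ with $c_j>0$.

The functions $s$ and $p$ are bounded uniformly in $j$.
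Hence $|u_j|/r$ and $|\n u_j|$ are uniformly bounded, by \eqref{eq:deriv}.
The speed $|\p_tu_j|=z|p|$ is $O(\gamma_j)$ for $z \leq \gamma_j\tau_1$.
By \eqref{eq:decay}, it is also $O(\gamma_j)$ for $\gamma_j\tau_1 \leq z \leq z_0$.
For $z \geq z_0$ it equals $|ds/d\zeta|=O(\beta_j)$.
Thus $\sup|\p_tu_j| \to 0$, and in particular the graphs are timelike for large $j$.

Fix a smooth compactly supported function $\chi(x)$ with $0 \leq \chi \leq 1$ and $\chi=1$ for $|x| \leq 3$.
Take $R$ with $|\n u_j| \leq R/2$ and $|\n(\chi u_j)| \leq R/2$ for all $j$.
Given a small $\delta>0$, choose $j$ with $|\p_tu_j| \leq \delta/2$.
Apply Lemma \ref{lem:cut} to the system \eqref{eq:sym} on $\{|v|<\delta,\ |X|<R\}$,
with the data $(\chi\,\p_tu_j,\n(\chi u_j))(-\eps,\cdot)$.
Let $(v,X)$ be the resulting solution, and put $u=\chi u_j(-\eps,\cdot)+\int_{-\eps}^t v\,dt$.
Then $\n u=X$, so $u$ solves \eqref{eq:MS}.
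After a translation in time, it is a bounded blow-up solution.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Blow-up for Born--Infeld connections} \label{sec:BI}

We now pass to the mirror side.

\begin{theorem} \label{thm:BI}
Let $d \geq 9$, let $R$ be as in Theorem \ref{thm:graph}, and let $\delta>0$ be small.
There is a connection on the trivial line bundle over $[0,T) \times \R^4 \times T^{d-4}$, for some $T<\infty$,
whose curvature $\sqrt{-1}\,F$ satisfies \eqref{eq:BI}
and gives a bounded blow-up solution of the Born--Infeld system
on the set where $|(F_{ij})|<R$ and $|(F_{0j})|<\delta$.
\end{theorem}

\begin{proof}
Let $u$ be the map in Theorem \ref{thm:graph}, regarded as a map into $\R^{d-4} \supset \R^5$.
Take the real Fourier--Mukai transform of its graph.
By Lemma \ref{lem:FM}, the form $F=du^a \wedge dy^a$ satisfies \eqref{eq:BI}.
Its electric components are the $\p_tu^a$, and its spatial components are the $\p_ju^a$.
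So the statements on the support, the values and the derivative of $F$ follow from those for $u$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Relations with other forms of the conjecture} \label{sec:scope}

The system of Theorem \ref{thm:main} satisfies all the hypotheses of Conjecture \ref{conj}.
In particular, its entropy identity does not use the constraint that $X$ is a gradient.
For the systems of Theorems \ref{thm:graph} and \ref{thm:BI} we do not claim a convex entropy.
They are hyperbolic and totally linearly degenerate by Proposition \ref{prop:LD},
and the first has the symmetric form \eqref{eq:sym}.

All our solutions have large data, so there is no conflict with the global existence theorems
in \cite{AAI, Lindblad, Speck}.
Majda's conjecture is sometimes read as a statement about typical data only.
We have not shown that our blow-up is stable, and we make no claim about that weaker statement.
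Our constructions also say nothing about Conjecture \ref{conj} for $n=1,2$,
or about the Born--Infeld equation in three space dimensions.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Notation} \label{app}

\begin{center}
\begin{tabular}{|l|l|}
\hline
Symbol & Description \\ \hline \hline
$\Oo$ & The open set of states of a first order system \\
$\n$ & The gradient in the space variables \\
$F_X$ & The 2-form $X^a_j\,dx^j \wedge dy^a$ of a matrix $X$ \\
$\eta$, $g$ & The Minkowski metric and the induced metric of a graph \\
$S$, $\Theta$ & The symmetric and skew-symmetric parts of $(\eta+F)^{-1}$ \\
$V_l$ & The traceless symmetric $l$-tensors on $\R^3$ \\
$H$ & The equivariant cubic map $\R^3 \to V_3$ of Section \ref{sec:three} \\
$\Lambda$ & The equivariant quartic map $\R^4 \to V_2$ of Section \ref{sec:four} \\
$q$, $s$ & $\rho_r$ and $\rho/r$ for a radial profile $\rho$ \\
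\hline
\end{tabular}
\end{center}

\end{document}
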